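\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\IA}{\mathrm{IA}}
\newcommand{\IO}{\mathrm{IO}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\epsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
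\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The smallest representations of $\Out(F_n)$\\ that do not factor through $\GL(n,\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the smallest complex representations of $\Out(F_n)$ that do not factor through $\GL(n,\Z)$. For every $n\geq 3$ their dimension is $\binom{n+1}{2}$. There are four of them if $n\geq 4$ and two if $n=3$.
The lower bound and the classification follow from a rigidity theorem in an exponential range: the smallest irreducible representation of $\Aut(F_n)$ that does not factor through $\GL(n,\Z)$ has dimension exactly $2^n-1$.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The action on the abelianization of a free group gives a surjection $\Out(F_n)\to\GL(n,\Z)$, and with it many linear representations of $\Out(F_n)$. Representations of other kinds are harder to find. Finite covers of graphs produce some~\cite{GL}, in dimensions that grow exponentially with $n$. Turchin and Willwacher~\cite{TW} found much smaller ones in the Hochschild-Pirashvili homology of a wedge of circles. Their examples are iterated extensions of representations of $\GL(n,\Z)$, and have since been studied as functors on the category of free groups, see for example~\cite{GH,Powell}.

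In this paper we find the smallest representations that do not factor through $\GL(n,\Z)$. We also show that the shape of the examples in~\cite{TW} is forced. Below an exponential bound, every representation of $\Aut(F_n)$ or $\Out(F_n)$ is an iterated extension of representations of $\GL(n,\Z)$.

\subsection*{Notation}
Representations are finite-dimensional and complex unless otherwise stated, and a character is a one-dimensional representation. The free group $F_n$ has basis $x_1,\dots,x_n$, and $H=H_1(F_n;\C)$ has the corresponding basis $e_1,\dots,e_n$. A bar denotes the image of a word in $H$, or of an automorphism in $\GL(n,\Z)$. The kernels of the maps from $\Aut(F_n)$ and $\Out(F_n)$ to $\GL(n,\Z)$ are $\IA_n$ and $\IO_n$.

Automorphisms act on the left, $[a,b]=aba^{-1}b^{-1}$, and $\inn(w)$ is the inner automorphism $y\mapsto wyw^{-1}$ of $F_n$. For a word $w$ that does not involve $x_i$ we define automorphisms that fix all generators but $x_i$:
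\[
r_i(w)\colon x_i\mapsto x_iw,\qquad l_i(w)\colon x_i\mapsto w^{-1}x_i,\qquad k_i(w)=l_i(w)r_i(w),\qquad \eps_i\colon x_i\mapsto x_i^{-1}.
\]
The maps $r_i$ and $l_i$ are homomorphisms with commuting images, and conjugation by $\eps_i$ exchanges them. We write $r_{ij}=r_i(x_j)$, and similarly $l_{ij}$ and $k_{ij}$. The following results will be used.
\begin{itemize}
\item (Nielsen) $\Aut(F_n)$ is generated by $\eps_1$, $r_{12}$ and the permutations of the basis. It is also generated by $\eps_n$ and all $r_{ij}$, $l_{ij}$.
\item (Magnus~\cite{Magnus}) $\IA_n$ is generated by the $k_{ij}$ and the $r_i([x_j,x_h])$ with distinct indices. It is the normal closure in $\Aut(F_n)$ of any one $k_{ij}$.
\item (Cohen--Pakianathan, Farb, Kawazumi~\cite[Theorem~6.1]{Kaw}) For $n\geq2$ the Johnson homomorphism gives a $\GL(n,\Z)$-equivariant isomorphism $H_1(\IA_n;\C)\cong\Hom(H,\Lambda^2H)$.
\item (Superrigidity~\cite[\S16]{BMS}) For $n\geq3$, every representation of $\SL(n,\Z)$ agrees on a subgroup of finite index with a rational representation of $\SL(n,\C)$.
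\end{itemize}
We use freely the classical theorems of Burnside, Clifford and Kolchin, and Chevalley's theorem that a tensor product of semisimple representations of any group is semisimple.

\subsection*{Main results}

The problem of finding the least dimension of a representation of $\Out(F_n)$, $n\geq3$, that does not factor through $\GL(n,\Z)$ is stated in~\cite{TW}. Theorem~1 of that paper gives the upper bound $n(n^2+5)/6$, the best that we know of. Kielak~\cite{K1} proved the lower bound $\binom{n+1}2$ for $n\geq6$, and $2n+1$ for $n=4,5$. We solve the problem in every rank.

\begin{thm}\label{t:min}
Let $n\geq3$. The least dimension of a representation of $\Out(F_n)$ that does not factor through $\GL(n,\Z)$ is
\[
\binom{n+1}{2}.
\]
It is attained by a non-split extension $0\to\Lambda^2H\to E_n\to H\to0$ defined over $\Q$. Every such representation of this dimension is isomorphic to one of
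\[
E_n,\qquad E_n\otimes\det,\qquad E_n^*,\qquad E_n^*\otimes\det.
\]
These are pairwise non-isomorphic if $n\geq4$, and form two isomorphism classes if $n=3$.
\end{thm}

For $n=3$ the minimum is therefore $6$, and not $7$ as stated in~\cite{K2,TW}. The assertion of~\cite{K2} that all six-dimensional representations of $\Out(F_3)$ factor through $\GL(3,\Z)$ is incorrect. We write out the counterexample $E_3$ in Subsection~\ref{ss:three}. Our proofs use neither~\cite{K1} nor~\cite{K2}.

The representation $E_n$ is built from known material. It is given by the traceless part of the cocycle that extends the Johnson homomorphism, for which see~\cite{Kaw,Satoh}. Most of our work goes into the next theorem, from which the rest of Theorem~\ref{t:min} follows.

\begin{thm}\label{t:exp}
Let $n\geq2$. Every irreducible representation of $\Aut(F_n)$ of dimension less than $2^n-1$ factors through $\GL(n,\Z)$. Equivalently, $\IA_n$ acts unipotently on every representation of dimension less than $2^n-1$.

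The bound is sharp: there is an irreducible representation of dimension $2^n-1$ that does not factor through $\GL(n,\Z)$. For odd $n$ it descends to $\Out(F_n)$.
\end{thm}

\begin{cor}\label{c:rat}
Let $n\geq5$. Every composition factor of a representation of $\Aut(F_n)$ or $\Out(F_n)$ of dimension less than $2^n-2$ comes from a rational representation of $\GL(n,\C)$. This fails in dimension $2^n-2$ for both groups.
\end{cor}

The earlier results of this kind that we know cover dimensions at most $2n-2$ for $\Aut(F_n)$~\cite{PR}, and less than $\binom{n+1}2$ for $\Out(F_n)$~\cite{K1}. It is conjectured that the inner automorphisms have virtually solvable image in every representation of $\Aut(F_n)$, $n\geq3$, see~\cite[\S9.2]{GL}. This is known for the inner automorphisms coming from a proper free factor~\cite{FP}, with a recent strengthening in~\cite{AG}. Theorem~\ref{t:exp} implies the conjecture in dimensions below $2^n-1$. For mapping class groups it is an open question whether there are irreducible representations of polynomial dimension that do not factor through the symplectic group, see~\cite[\S1]{Brev}. Theorem~\ref{t:exp} answers the analogous question for free groups in the negative.

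The examples are constructed in Section~\ref{s:ex}. Theorem~\ref{t:exp} is proved by induction on $n$ in Sections~\ref{s:spec}--\ref{s:grading}. Like Formanek and Procesi~\cite{FP}, we restrict to commuting free subgroups of $\Aut(F_n)$, and like Kielak~\cite{K1} we use the eigenspaces of the involutions $\eps_i$. This reduces the problem to the case of unipotent $r_{ij}$. In that case the representation has a grading by $\Z/2(n-1)$, and the dimension bound either lifts this grading to a filtration or forces each piece to be irreducible. Theorem~\ref{t:min} and Corollary~\ref{c:rat} are deduced in Section~\ref{s:min}.

\section{Two representations from the Johnson cocycle}\label{s:ex}

\subsection{The cocycle}
Make $H\oplus\Lambda^2H$ into the free two-step nilpotent Lie algebra on $H$, with $[u,v]=u\wedge v$. It is a group under $u\cdot v=u+v+\frac12[u,v]$. Let $\theta$ be the homomorphism from $F_n$ to this group with $\theta(x_i)=e_i$. For $\phi\in\Aut(F_n)$ there is a unique Lie algebra map $\phi_*$ with $\phi_*\theta=\theta\phi$, and this defines an action of $\Aut(F_n)$. Write
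\[
\phi_*(v)=\bar\phi v+\tau(\phi)(\bar\phi v),\qquad v\in H,\quad \tau(\phi)\in\Hom(H,\Lambda^2H).
\]
Then $\tau(\phi\psi)=\tau(\phi)+\bar\phi\cdot\tau(\psi)$, and the restriction of $\tau$ to $\IA_n$ is the Johnson homomorphism. The cocycle $\tau$ vanishes on the $\eps_i$ and on permutations, and
\begin{equation}\label{eq:tau}
\tau(r_{ij})=\tfrac12\,e_i^*\otimes e_i\wedge e_j,\qquad
\tau(k_{ij})=e_i^*\otimes e_i\wedge e_j,\qquad
\tau(\inn(w))=\ad_{\bar w},
\end{equation}
where $\ad_u(v)=u\wedge v$. Define a $\GL(H)$-equivariant map
\[
\dv\colon\Hom(H,\Lambda^2H)\to H,\qquad \dv(\xi\otimes u\wedge v)=\xi(v)u-\xi(u)v.
\]
One has $\dv(\ad_u)=(n-1)u$. Hence
\begin{equation}\label{eq:split}
\Hom(H,\Lambda^2H)=U\oplus\ad_H,\qquad U=\ker\dv,\qquad \dim U=(n-2)\binom{n+1}2.
\end{equation}
For $n\geq3$ the module $U$ is irreducible under $\SL(H)$ by Pieri's rule, and $H_1(\IO_n;\C)\cong U$ by~\eqref{eq:tau}.

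\subsection{The extension $E_n$}
Let $\tau_0$ be the $U$-component of $\tau$:
\[
\tau_0(\phi)=\tau(\phi)-\tfrac1{n-1}\,\ad_{\dv\tau(\phi)}.
\]
We let $\phi$ act on $E_n=H\oplus\Lambda^2H$ by
\begin{equation}\label{eq:En}
v+\omega\ \longmapsto\ \bar\phi v+\tau_0(\phi)(\bar\phi v)+\bar\phi\omega,\qquad v\in H,\ \omega\in\Lambda^2H.
\end{equation}

\begin{prop}\label{p:En}
For $n\geq3$, formula~\eqref{eq:En} defines a representation of $\Out(F_n)$ of dimension $\binom{n+1}2$ that does not factor through $\GL(n,\Z)$.
\end{prop}

\begin{proof}
The projection onto $U$ is equivariant, so $\tau_0$ is a cocycle and~\eqref{eq:En} is a representation of $\Aut(F_n)$. An inner automorphism $\phi$ has $\bar\phi=1$ and $\tau_0(\phi)=0$ by~\eqref{eq:tau}, so it acts trivially. The element $k_{12}\in\IA_n$ has $\tau_0(k_{12})=e_1^*\otimes e_1\wedge e_2+\frac1{n-1}\ad_{e_2}$. It therefore sends $e_3$ to $e_3+\frac1{n-1}e_2\wedge e_3$.
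\end{proof}

\subsection{The case of rank three}\label{ss:three}
Put $e_{ij}=e_i\wedge e_j$. On $E_3$ the $\eps_i$ and the permutations act on $H$ and $\Lambda^2H$ in the usual way. The remaining generator $r_{12}$ fixes $e_2$, $e_{12}$, $e_{23}$ and sends
\[
e_1\mapsto e_1+e_2+\tfrac14e_{12},\qquad e_3\mapsto e_3+\tfrac14e_{23},\qquad e_{13}\mapsto e_{13}+e_{23}.
\]
Thus $k_{12}=(\eps_1r_{12})^2$ sends $e_1\mapsto e_1+\frac12e_{12}$ and $e_3\mapsto e_3+\frac12e_{23}$, and fixes the other basis vectors. Exchanging the indices $1$ and $3$ gives the inverse operator. So the inner automorphism $k_{12}k_{32}$ acts trivially, while $k_{12}$ does not.

\subsection{An affine action}
Since $\dv\tau$ is a cocycle, $\phi*v=\bar\phi v+\dv\tau(\phi)$ is an affine action of $\Aut(F_n)$ on $H$. It preserves $T=\frac12(e_1+\dots+e_n)+\Z^n$. This is clear for the $\eps_i$ and the permutations, and $r_{12}*v=v+(v_1-\frac12)e_2$.

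\begin{prop}\label{p:affine}
For $n\geq2$, the functions with sum zero on $T/2\Z^n$ form an irreducible representation of $\Aut(F_n)$ of dimension $2^n-1$ on which $\IA_n$ acts non-trivially. For odd $n$ it descends to $\Out(F_n)$.
\end{prop}

\begin{proof}
By~\eqref{eq:tau}, $k_{ij}$ acts as the translation by $-e_j$. The linear parts of the action exhaust $\GL(n,\F_2)$. So $\Aut(F_n)$ acts on the $2^n$ points of $T/2\Z^n$ through the full affine group, which is doubly transitive. This gives irreducibility. Finally, $\inn(w)$ is the translation by $(n-1)\bar w$.
\end{proof}

\begin{rem}
Proposition~\ref{p:En} holds over every field in which $2(n-1)$ is invertible. So the lower bound of~\cite{K1}, which for $n\geq6$ is valid also in characteristic $p>n+1$, is sharp in those characteristics too. Some restriction on $p$ is needed. If $p$ divides $n-1$, the affine action on $T/p\Z^n$ gives an $(n+1)$-dimensional representation of $\Out(F_n)$ over $\F_p$ that is non-trivial on $\IO_n$.
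\end{rem}

\section{The eigenvalues of Nielsen automorphisms}\label{s:spec}

The second part of Theorem~\ref{t:exp} is Proposition~\ref{p:affine}. We prove the first part by induction on $n$.

Let $n=2$. Since $\eps_1$ and $\eps_2$ are conjugate, the involution $\Delta=\eps_1\eps_2$ has determinant $1$ in any representation. In dimension at most $2$ it is therefore scalar. As $\Delta r_{12}\Delta=l_{12}^{-1}$, the element $k_{12}$ acts trivially, and so does $\IA_2$.

From now until the end of Section~\ref{s:grading} we let
\[
n\geq3,\qquad m=n-1,\qquad q=2^m-1,
\]
and we assume Theorem~\ref{t:exp} in rank $m$. We fix an irreducible representation $V$ of $\Aut(F_n)$ with $\dim V\leq2q=2^n-2$. We must show that one of the $k_{ij}$ acts trivially on $V$.

Let $F=\langle x_1,\dots,x_m\rangle$, and view $A=\Aut(F)$ as a subgroup of $\Aut(F_n)$ fixing $x_n$. We abbreviate $r_n,l_n,k_n,\eps_n$ to $r,l,k,\eps$. For $\phi\in A$ and $w\in F$ one has $\phi\, r(w)\phi^{-1}=r(\phi w)$, and likewise for $l$ and $k$. The element $\eps$ commutes with $A$. If $c(w)\in A$ is the inner automorphism of $F$ given by $w$, then
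\begin{equation}\label{eq:c}
c(w)=r(w)\,l(w)\,\inn(w).
\end{equation}
The three subgroups $r(F)$, $l(F)$, $\inn(F)$ commute with each other.

\subsection{Consequences of the induction hypothesis}

\begin{lemma}\label{l:orbits}
Let $d\geq2$. The $\GL(d,\Z)$-orbit of a non-trivial character of $\Z^d$ has $2^d-1$ elements if the character has order $2$, and at least $3^d-1$ elements otherwise. In particular, a character of $F$ whose $A$-orbit has at most $2q$ elements has order at most $2$.
\end{lemma}

\begin{proof}
A character of infinite order has an infinite orbit under some elementary matrix. The characters of a given finite order form one orbit. A character of finite order greater than $2$ has a power of order $4$ or of odd prime order $p$, and the orbit of this power has $4^d-2^d$ or $p^d-1$ elements. For the last claim note that $3^m-1>2q$.
\end{proof}

\begin{lemma}\label{l:ind}
\textup{(a)} If $c(F)$ acts semisimply on an $A$-module of dimension less than $q$, then it acts trivially.

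\textup{(b)} Let $m\geq3$, and let $\alpha$ be an irreducible representation of $F$ of dimension $a\geq2$. If the $A$-orbit of its isomorphism class has fewer than $2^{m-1}$ elements, then $2(a^2-1)\geq q$.
\end{lemma}

\begin{proof}
(a) The group $c(F)\subset\IA_m$ acts unipotently by the induction hypothesis.

(b) The permutation representation on the orbit has finite image and dimension less than $q$. So $\IA_m$ acts trivially on it, by the induction hypothesis. The images of the $r_{mj}$, $j<m$, generate a subgroup $\Z^{m-1}\subset\GL(m,\Z)$ normalized by $\GL(m-1,\Z)$. The trivial character of this subgroup occurs in the permutation representation. If another one occurred, the dimension would be at least $2^{m-1}$ by Lemma~\ref{l:orbits}. Hence $\SL(m,\Z)$ acts trivially, and the orbit has at most two elements.

The algebra $\bigoplus_{\alpha'}\End(\alpha')$, with $\alpha'$ running over the orbit, is the quotient of $\C F$ by an $A$-invariant ideal. Its traceless part is an $A$-module of dimension at most $2(a^2-1)$. The group $c(F)$ acts on it by conjugation, semisimply and non-trivially. Now apply (a).
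\end{proof}

\subsection{Restriction to $r(F)\times l(F)$}

\begin{prop}\label{p:spec}
Every composition factor of $V$ as an $r(F)\times l(F)$-module has the form $\alpha\otimes\alpha$, where $\alpha$ is a character of $F$ of order at most $2$.
\end{prop}

\begin{proof}
Let $P$ be the group generated by $r(F)$, $l(F)$, $A$ and $\eps$, and let $W$ be a composition factor of $V$ as a $P$-module. The subgroups $r(F)\times l(F)$ and $\inn(F)$ are normal in $P$. By Clifford's theorem
\[
W=\bigoplus_{(\alpha,\beta)\in\cO}\alpha\otimes\beta\otimes M_{\alpha\beta},
\]
where $\cO$ is one orbit of $A\times\langle\eps\rangle$ on pairs of irreducible representations of $F$. The groups $r(F)$, $l(F)$, $\inn(F)$ act semisimply on the first, second and third factor respectively, and all $M_{\alpha\beta}$ have the same dimension. By~\eqref{eq:c}, $c(F)$ acts diagonally on each summand, hence semisimply.

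\smallskip
\emph{Step 1: $\alpha\cong\beta$ for $(\alpha,\beta)\in\cO$.}
Suppose not. Then $\eps$ permutes the summands without fixing any, so it has trace $0$ on $W$. Its two eigenspaces are $A$-modules of dimension $\frac12\dim W$.

Assume first that $\dim W<2q$. By Lemma~\ref{l:ind}(a), $c(F)$ acts trivially on $W$. If a tensor product of operators is the identity, then each factor is scalar, so $\alpha$ and $\beta$ are characters. By Lemma~\ref{l:orbits} they have order at most $2$. Then $|\cO|=2q$ if one of them is trivial, and $|\cO|=q(q-1)\geq2q$ otherwise. This contradicts $\dim W<2q$.

Hence $W=V$ has dimension $2q$. Since $\eps_1$ is conjugate to $\eps$ in $\Aut(F_n)$, it also has trace $0$. The common fixed space of $\eps_1$ and $\eps$ then has dimension $\frac14(2q+\tr(\eps_1\eps))$. As $q$ is odd, $\tr(\eps_1\eps)\neq0$. So $\eps_1\eps$ preserves some summand, and for that summand $\beta\cong\alpha\circ\eps_1$.

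Put $a=\dim\alpha=\dim\beta$. If $a=1$, then $\alpha$ has order at most $2$, so $\beta=\alpha\circ\eps_1=\alpha$, which we have excluded. Thus $a\geq2$. Since $|\cO|$ is even, $a^2$ divides $q$, and $a$ is odd. As $q\equiv3\pmod4$, we get $q\geq3a^2$, and in particular $m\geq3$. Moreover $|\cO|\leq2q/9<2^{m-1}$. Lemma~\ref{l:ind}(b) now gives $2(a^2-1)\geq q\geq 3a^2$, which is absurd.

\smallskip
\emph{Step 2: $\dim\alpha=1$, unless $n=3$ and $\dim\alpha=2$.}
Suppose that $a=\dim\alpha\geq2$. By Schur's lemma, an element $\phi\in A$ maps a summand $\alpha\otimes\alpha\otimes M$ to a summand $\alpha'\otimes\alpha'\otimes M'$ by a map $g\otimes g\otimes h$, where $g\alpha(w)g^{-1}=\alpha'(\phi w)$. Therefore $\bigoplus\Lambda^2\alpha\otimes M_{\alpha\alpha}$ is an $A$-submodule of $W$. Its dimension is less than $\frac12\dim W\leq q$. By Lemma~\ref{l:ind}(a) all operators $\Lambda^2\alpha(w)$ are scalar. For $a\geq3$ this would make all $\alpha(w)$ scalar. So $a=2$ and $|\cO|\leq 2q/4<2^{m-1}$. If $m\geq3$, Lemma~\ref{l:ind}(b) gives $6\geq q\geq7$, a contradiction.

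\smallskip
\emph{Step 3: the case $n=3$, $\dim\alpha=2$ does not occur.}
Here $\dim V\leq6$, so $W=\alpha\otimes\alpha$ and the class of $\alpha$ is $A$-invariant. Thus $\det\alpha=1$, and $x_1$, $x_2$, $x_1x_2$, $x_1x_2^{-1}$ have a common trace $t$. The trace identities in $\SL(2,\C)$ give $t^2=2t$ and $\tr\alpha([x_1,x_2])=3t^2-t^3-2$. The latter trace differs from $2$ because $\alpha$ is irreducible. So $t=0$, and we may take $\alpha(x_1)=\mathbf i$ and $\alpha(x_2)=\mathbf j$, the quaternion units.

The other composition factors of the $P$-module $V$ have total dimension at most $2$. By Steps 1 and 2 and Lemma~\ref{l:orbits}, $r(F)\times l(F)$ acts trivially on them. So for $j,h\in\{1,2\}$ each joint eigenvalue of the commuting operators $r_{3j}$, $l_{3h}$ is $(1,1)$ or lies in $\{\pm\ii\}^2$. These four operators therefore have the same generalized eigenspace $Z_3$ for the eigenvalue $1$, and the same sum $Y$ of the remaining generalized eigenspaces. Both spaces are invariant under $r(F)\times l(F)$, and $\dim Z_3\leq2$. The space $Y$ is the only submodule isomorphic to $\alpha\otimes\alpha$, so it is $A$-invariant. Define $Z_1$ and $Z_2$ in the same way, so that permutations of the basis permute the $Z_i$.

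The element $r_{21}\in A$ acts on $Y$ as $\lambda\,g\otimes g$, where $\lambda$ is a scalar and $g=(1-\mathbf i)/\sqrt2$. Its eigenvalues on $Y$ are $\lambda,\lambda,\ii\lambda,-\ii\lambda$. They must lie in $\{1,\pm\ii\}$, since $r_{21}$ is conjugate to $r_{31}$. Hence $\lambda=1$. As $\dim Z_2\leq2$, we obtain $\Lambda^2\alpha\subset Z_2\subset Y$. The transposition of $x_1$ and $x_2$ preserves $\Lambda^2\alpha$, so also $\Lambda^2\alpha\subset Z_1$. Thus $Z_1\cap Z_2\neq0$ and $Z_2\cap Z_3=0$, contradicting the symmetry.

\smallskip
We have shown that $\alpha\cong\beta$ is a character. Its order is at most $2$ by Lemma~\ref{l:orbits}.
\end{proof}

\section{Reduction to the unipotent case}\label{s:unip}

From now on we use the same letter for a group element and its operator on $V$. By Proposition~\ref{p:spec}, the commuting operators $r(w)$ and $l(w)$ have the same semisimple part $s(w)$, and $s(w)^2=1$. This operator is a polynomial in $r(w)$ and also in $l(w)$, so it commutes with $l(F)$ and with $r(F)$. We obtain a decomposition into $r(F)\times l(F)$-modules
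\[
V=\bigoplus_{\alpha^2=1}V_\alpha,\qquad s(w)|_{V_\alpha}=\alpha(w).
\]
The unipotent parts $r^u(w)=s(w)r(w)$ and $l^u(w)=s(w)l(w)$ are commuting unipotent representations of $F$. In particular $k=l^ur^u$ is a unipotent representation of $F$. The same holds with any index $i$ in place of $n$, and we use the notation $s_{ij}$, $r^u_{ij}$, $l^u_{ij}$ accordingly.

\subsection{Three modules over $\Aut(F_{n-1})$}
Let $I\subset\C F$ be the augmentation ideal, and let $H_F=I/I^2=H_1(F;\C)$. Make $\End(V)$ a $\C F$-module by $w\cdot X=k(w)Xk(w)^{-1}$. For $j\leq m$ put $X_j=\log r^u_{jn}$ and $Y_j=\log l^u_{jn}$. We define subspaces of $\End(V)$ by
\[
\cR=r^u(I),\qquad \cL=l^u(I),\qquad \cM=\sum_{j=1}^m\C F\cdot X_j.
\]
They have filtrations $\cR^d=r^u(I^d)$, $\cL^d=l^u(I^d)$ and $I^d\cM$. These end in $0$, because $r^u$, $l^u$ and $k$ are unipotent.

\begin{lemma}\label{l:modules}
These filtered spaces are invariant under conjugation by $A$. There are $A$-equivariant surjections
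\[
H_F^{\otimes d}\to\cR^d/\cR^{d+1},\qquad H_F^{\otimes d}\to\cL^d/\cL^{d+1},\qquad H_F^{\otimes d}\otimes H_F^*\to I^d\cM/I^{d+1}\cM.
\]
Moreover $Y_j\in\cM$ and $\log k_{jn}\in I\cM$.
\end{lemma}

\begin{proof}
The claims about $\cR$ and $\cL$ follow from $I^d/I^{d+1}=H_F^{\otimes d}$. Evaluating on the generators of $F_n$ gives
\[
k(x_j)\,r_{jn}\,k(x_j)^{-1}=l_{jn}^{-1},\qquad r_{12}\,l_{2n}\,r_{12}^{-1}=l_{2n}\,r_{1n}.
\]
The first identity says that $Y_j=-x_j\cdot X_j$. Hence $Y_j\in\cM$ and $\log k_{jn}=X_j+Y_j=(1-x_j)\cdot X_j\in I\cM$. It also shows that $Y_j$ may replace $X_j$ as a generator of $\cM$, and that $Y_j\equiv-X_j$ modulo $I\cM$.

For $\phi\in A$ we have $\phi(w\cdot X)\phi^{-1}=\phi(w)\cdot(\phi X\phi^{-1})$. So it suffices to compute the action of Nielsen's generators of $A$ on generators of $\cM$. Permutations permute the $X_j$. The element $\eps_1$ sends $X_1$ to $Y_1$ and fixes the other $X_j$. The element $r_{12}$ fixes $Y_1$ and the $X_j$ with $j\geq3$. By the second identity, whose factors $l_{2n}$ and $r_{1n}$ commute, it sends $Y_2$ to $Y_2+X_1$.

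Hence $\cM$ and all $I^d\cM$ are $A$-invariant. Modulo $I\cM$, the element $\eps_1$ changes the sign of $X_1$, and $r_{12}$ fixes $X_1$ and sends $X_2$ to $X_2-X_1$. Thus $e_j^*\mapsto X_j$ is an equivariant surjection $H_F^*\to\cM/I\cM$. The remaining surjections are given by the multiplication $I^d/I^{d+1}\otimes\cM/I\cM\to I^d\cM/I^{d+1}\cM$.
\end{proof}

Let $\cU\subset\GL(V)$ be the group generated by all $r^u_{ij}$ and $l^u_{ij}$.

\begin{lemma}\label{l:U}
For distinct $i,j,h$ one has
\begin{equation}\label{eq:st}
r^u_{hj}\,r^u_{ih}\,(r^u_{hj})^{-1}=r^u_{ih}\,r^u_{ij},\qquad
r^u_{hj}\,l^u_{ih}\,(r^u_{hj})^{-1}=l^u_{ih}\,l^u_{ij}.
\end{equation}
The group $\cU$ is generated by the $r^u_{nj}$, $l^u_{nj}$, $r^u_{jn}$, $l^u_{jn}$ with $j\leq m$. It commutes with all $s_{ij}$ and is normalized by $\Aut(F_n)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:modules}, conjugation by $r_{12}$ is unipotent on $\cR$, $\cL$ and $\cM$. So its semisimple part, which is conjugation by $s_{12}$, is trivial on these spaces. Thus $s_{12}$ commutes with $r^u_{nj}$, $l^u_{nj}$, $r^u_{jn}$, $l^u_{jn}$. Permuting the indices, we see that $s_{hj}$ commutes with $r^u_{ih}$ and $l^u_{ih}$.

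Now take unipotent parts in $r_{hj}r_{ih}r_{hj}^{-1}=r_i(x_hx_j)$ and $r_{hj}l_{ih}r_{hj}^{-1}=l_i(x_hx_j)$. Since $r_i^u$ and $l_i^u$ are homomorphisms, this gives~\eqref{eq:st}. The case $h=n$ gives the claim about generators. So $s_{12}$ commutes with $\cU$, and by symmetry so does every $s_{ij}$. Finally, $\cU$ is normalized by permutations, by $\eps_1$, and by $r_{12}=s_{12}r^u_{12}$.
\end{proof}

\subsection{The case of a non-trivial eigenvalue}

\begin{prop}\label{p:nonunip}
If $V_\alpha\neq0$ for some $\alpha\neq1$, then $r_{ij}=l_{ij}$ and $r_{ij}^2=1$ on $V$. In particular $k_{ij}=1$.
\end{prop}

\begin{proof}
The group $A$ permutes the $q$ spaces $V_\alpha$, $\alpha\neq1$, transitively. So they have a common dimension, equal to $1$ or $2$. On such a space $r^u(w)=1+f(w)N$, for an operator $N\neq0$ and some $f\in H_F^*$, unless the dimension is $1$ and $r^u$ is trivial. If $f\neq0$, the line $\C f$ is invariant under the stabilizer of $\alpha$. This is impossible, since a subgroup of finite index in $\GL(m,\Z)$ acts irreducibly on $H_F^*$. So $r^u$, and likewise $l^u$, is trivial on $V_\alpha$ for all $\alpha\neq1$.

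The space $Z=\ker(s_{n1}+1)$ is a non-zero sum of such $V_\alpha$. It is $\cU$-invariant by Lemma~\ref{l:U}, and the $r^u_{nj}$, $l^u_{nj}$ act trivially on it. By~\eqref{eq:st} with $h=n$, so do $r^u_{ij}$ and $l^u_{ij}$ for $i,j\leq m$. By~\eqref{eq:st} with $j=n$, so do $r^u_{in}$ and $l^u_{in}$. Thus $\cU$ has a non-zero fixed vector. Its fixed space is $\Aut(F_n)$-invariant and $V$ is irreducible, so $\cU=1$. Hence $r_{ij}=s_{ij}=l_{ij}$.
\end{proof}

\section{A cyclic grading. Proof of Theorem~\ref{t:exp}}\label{s:grading}

It remains to treat the case $s=1$, in which all $r_i(w)$, $l_i(w)$ and $k_i(w)$ are unipotent on $V$. By Lemma~\ref{l:U} and Burnside's theorem, the algebra $\End(V)$ is then generated by $\cR$, $\cL$, $\cM$ and $\eps$.

\subsection{Construction of the grading}
Let $G$ be the Zariski closure of the image of $A$ in $\GL(V)\times\GL(H_F)$. The second projection is a surjection
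\[
\pi\colon G\to\SL^\pm(H_F)=\{g:\det g=\pm1\}.
\]
By Zariski density, $G$ commutes with $\eps$ and preserves the filtered spaces of Lemma~\ref{l:modules}, and the surjections of that lemma are $G$-equivariant. Put $\zeta=e^{\pi\ii/m}$, a primitive $2m$-th root of unity. Note that $\zeta\,\id\in\SL^\pm(H_F)$.

\begin{lemma}\label{l:grading}
\textup{(a)} The group $\IA_m$ acts unipotently on $V$.

\textup{(b)} There is $z\in G$ with $\pi(z)=\zeta\,\id$, and a decomposition $V=\bigoplus_{d\in\Z/2m}V^d$ such that $z$ acts on $V^d$ as $\lambda\zeta^d$, for a constant $\lambda$. Either some $V^d$ is zero, or $\eps$ acts as a scalar on each $V^d$.
\end{lemma}

\begin{proof}
The kernel of $\pi$ acts unipotently on $\cR$, $\cL$, $\cM$ and $\C\eps$, hence on the algebra $\End(V)$ that they generate. Choose a Levi decomposition $G=G_u\rtimes S$, with $G_u$ unipotent and $S$ reductive but possibly disconnected~\cite{Mostow}. Then $\pi(G_u)=1$ and $\pi(S)=\SL^\pm(H_F)$. The reductive group $S_0=S\cap\ker\pi$ acts on $\End(V)$ both semisimply and unipotently, hence trivially. So $S_0$ consists of scalars on $V$, and $\ker\pi=G_u\times S_0$.

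(a) The resulting homomorphism $\IA_m\to S_0$ is trivial on Magnus' generators, since they are unipotent on $V$. Thus $\IA_m$ maps to $G_u$.

(b) The derived subgroup $S'$ of the identity component of $S$ maps onto $\SL(H_F)$ with central kernel. Since $\SL(H_F)$ is simply connected, this is an isomorphism. Choose $z\in S$ with $\pi(z)=\zeta\,\id$. The map $g\mapsto[z,g]$ is a homomorphism $S'\to S_0$, so it is trivial. As $z^{2m}\in S_0$ is scalar, the eigenspaces $V^d$ of $z$ give a decomposition of the stated form. They are $S'$-modules.

The central element $\zeta^2\id$ of $S'=\SL(H_F)$ differs from $z^2$ by a scalar. After shifting the index $d$ we may therefore assume that it acts on $V^d$ as $\zeta^{2d}$. Let $d\equiv j\pmod m$ with $0\leq j<m$. Every irreducible $\SL(H_F)$-module with this central character has among its weights those of the minuscule module $\Lambda^jH_F$. So its dimension is at least $\binom mj$. If no $V^d$ is zero, then
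\[
2q\geq\dim V\geq2\sum_{j=0}^{m-1}\binom mj=2q.
\]
Equality forces each $V^d$ to be irreducible under $S'$. Since $\eps$ commutes with $G$, it is then scalar on each $V^d$.
\end{proof}

We say that an operator $X$ has degree $e\in\Z/2m$ if $zXz^{-1}=\zeta^eX$, that is, if $XV^d\subset V^{d+e}$ for all $d$. Let $\cJ\subset\End(V)$ be the image of the augmentation ideal of $\C[\IA_m]$.

\begin{lemma}\label{l:degrees}
Each of the non-unital algebras $\cR$, $\cL$, $\cJ$ is generated by operators of degree~$1$. The $\C F$-module $I\cM$ is generated by operators of degree~$0$.
\end{lemma}

\begin{proof}
The three algebras are nilpotent, the last by Lemma~\ref{l:grading}(a). Their quotients $\cR/\cR^2$ and $\cL/\cL^2$ are equivariant images of $H_F$. The quotient $\cJ/\cJ^2$ is an equivariant image of $H_1(\IA_m;\C)=\Hom(H_F,\Lambda^2H_F)$. These maps are $G$-equivariant by density, so $z$ acts on all three quotients as $\zeta$. Conjugation by $z$ has finite order, so in each algebra the square has a $z$-invariant complement. This complement has degree $1$, and it generates the algebra by nilpotency.

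In the same way, $z$ acts trivially on $I\cM/I^2\cM$, which is an image of $H_F\otimes H_F^*$. An invariant complement to $I^2\cM$ has degree $0$. It generates $I\cM$ because $I$ acts nilpotently.
\end{proof}

\subsection{The proof of Theorem~\ref{t:exp}}
We consider the two alternatives of Lemma~\ref{l:grading}(b).

Suppose that $\eps$ is scalar on each $V^d$. Then it commutes with all operators of degree $0$. On the other hand $\eps r_{jn}\eps=r_{jn}^{-1}$ and $\eps k(w)\eps=k(w)$, so $\eps$ anticommutes with every element of $\cM$. Thus $\cM$ contains no non-zero operator of degree $0$, and $I\cM=0$ by Lemma~\ref{l:degrees}. By Lemma~\ref{l:modules}, $k_{jn}=1$, as required.

Suppose now that some $V^d$ is zero. Shift the indices so that $V^0=0$, and filter $V$ by the subspaces $V^d\oplus\dots\oplus V^{2m-1}$, $1\leq d\leq2m-1$. Operators of degree $0$ preserve this filtration, and operators of degree $1$ raise it. By Lemma~\ref{l:degrees}, the groups $r(F)$, $l(F)$ and $\IA_m$ preserve the filtration and act trivially on the associated graded space. In particular $k(F)$ preserves it. By Lemma~\ref{l:degrees} again, so does every element of $I\cM$.

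We claim that $\IA_n$ preserves the filtration. The only Magnus generators not yet covered are, up to inversion, the $k_{jn}$ and the $r_j([x_h,x_n])$ with $j,h\leq m$. We have $k_{jn}\in\exp(I\cM)$, and
\[
r_j([x_h,x_n])=\bigl(r_{jh}\,k_{jn}\,r_{jh}^{-1}\bigr)\,k_{jn}^{-1}.
\]
Both factors lie in $\exp(I\cM)$, because $I\cM$ is $A$-invariant. This proves the claim.

By Clifford's theorem, $V$ is a semisimple $\IA_n$-module. It is therefore isomorphic to its associated graded module, on which $k_{n1}\in k(F)$ acts trivially. Hence $k_{n1}=1$ on $V$. This completes the induction.
\hfill\qed

\section{Small representations of $\Out(F_n)$. Proof of Theorem~\ref{t:min}}\label{s:min}

\subsection{The proof of Theorem~\ref{t:min}}
Existence is Proposition~\ref{p:En}. Let $V$ be a representation of $\Out(F_n)$ with $\dim V\leq\binom{n+1}2$ on which $\IO_n$ acts non-trivially. Since $\binom{n+1}2\leq2^n-2$ for $n\geq3$, Theorem~\ref{t:exp} shows that the augmentation ideal $J$ of $\C[\IO_n]$ acts nilpotently. So $JV/J^2V\neq0$. As $J/J^2\cong U$, we get a non-zero surjection of $\GL(n,\Z)$-modules
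\begin{equation}\label{eq:surj}
U\otimes V/JV\longrightarrow JV/J^2V.
\end{equation}

By superrigidity there is a normal subgroup $\Gamma$ of finite index in $\GL(n,\Z)$, contained in $\SL(n,\Z)$, on which these modules agree with rational representations of $\SL(n,\C)$. Since $\Gamma$ is Zariski dense in $\SL(n,\C)$, the map~\eqref{eq:surj} is equivariant for these rational structures. Hence there are irreducible $\SL(n,\C)$-summands $B\subset V/JV$ and $C\subset JV/J^2V$ with
\[
U\subset\Hom(B,C),\qquad \dim B+\dim C\leq\dim V\leq\tbinom{n+1}2.
\]
If one of $B$, $C$ were trivial, the other would have dimension $\dim U\geq\binom{n+1}2$, which is too large. So both have dimension at least $n$, and hence at most $\binom n2$.

The non-trivial irreducible $\SL(n,\C)$-modules of dimension at most $\binom n2$ are $H$, $\Lambda^2H$ and their duals. Indeed, the Weyl orbit of the highest weight has at most $\binom n2$ elements. So that weight is a multiple of the highest weight of one of these modules, and proper multiples give larger dimensions.

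For $n\geq4$ we have $\dim B\cdot\dim C\geq\dim U>n^2$. It follows that the two dimensions are $n$ and $\binom n2$, in some order. For $n=3$ this holds trivially. Therefore
\[
\dim V=\tbinom{n+1}2,\qquad V/JV=B,\qquad JV=C,\qquad J^2V=0,
\]
which proves the lower bound.

Replacing $V$ by $V^*$ if necessary, assume that $\dim B=n$. A scalar matrix $\omega\,\id\in\SL(n,\C)$ acts on $U$ as $\omega$. It acts on $C$ as $\omega^{\pm2}$, so the centre acts non-trivially on $C$. This excludes $B\cong H^*$. Thus $B\cong H$, the matrix $\omega\,\id$ acts on $C$ as $\omega^2$, and $C\cong\Lambda^2H$.

The spaces $\Hom_\Gamma(H,B)$ and $\Hom_\Gamma(\Lambda^2H,C)$ are characters of $\GL(n,\Z)$, so each is trivial or $\det$. After twisting $V$ by $\det$ if necessary, we have $B\cong H$ and $C\cong\Lambda^2H\otimes\chi$ as $\GL(n,\Z)$-modules, with $\chi\in\{1,\det\}$. By~\eqref{eq:surj} and~\eqref{eq:split}, $U\cong U\otimes\chi$. Since $U$ is irreducible under $\SL(n,\Z)$, any such isomorphism is scalar, and so $\chi=1$.

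Thus $V$ is a non-split extension of $H$ by $\Lambda^2H$. Such extensions are given by non-zero classes in $H^1(\Out(F_n);\Hom(H,\Lambda^2H))$. The group $H^1(\GL(n,\Z);\Hom(H,\Lambda^2H))$ vanishes, because the central element $-\id$ acts on the coefficients as $-1$. By the inflation-restriction sequence,
\[
H^1\bigl(\Out(F_n);\Hom(H,\Lambda^2H)\bigr)\hookrightarrow\Hom_{\GL(n,\Z)}\bigl(U,\Hom(H,\Lambda^2H)\bigr)=\C.
\]
All non-split extensions are therefore isomorphic as modules, and $V\cong E_n$.

Finally, for the four representations in the theorem, $V/JV$ is $H$, $H\otimes\det$, $\Lambda^2H^*$ and $\Lambda^2H^*\otimes\det$ respectively. For $n\geq4$ these are pairwise non-isomorphic. For $n=3$ the first two are non-isomorphic, while $\Lambda^2H^*\cong H\otimes\det$. The argument above then gives $E_3^*\cong E_3\otimes\det$.
\hfill\qed

\subsection{The proof of Corollary~\ref{c:rat}}
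Let $V$ be irreducible of dimension less than $2^n-2$. By Theorem~\ref{t:exp} it is a $\GL(n,\Z)$-module. By Section~\ref{s:unip}, the elementary matrices act on it either unipotently or as non-trivial involutions.

For $n\geq3$, the quotient of $\SL(n,\Z)$ by the normal closure of the square of an elementary matrix is $\SL(n,\F_2)$~\cite{Mennicke}. For $n\geq5$, every non-trivial representation of this finite group has dimension at least $2^n-2$~\cite{TZ}. So the second case cannot occur.

In the first case, $V$ agrees with a rational representation of $\SL(n,\C)$ on a subgroup of finite index. A unipotent operator is determined by any positive power of it. So the two agree on the elementary matrices, and hence on $\SL(n,\Z)$. Extend an irreducible summand to a rational $\GL(n,\C)$-module $V_0$. Then $\Hom_{\SL(n,\Z)}(V_0,V)$ is a non-zero representation of $\GL(n,\Z)/\SL(n,\Z)$, and therefore $V$ is $V_0$ or $V_0\otimes\det$.

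The functions with sum zero on $\F_2^n\setminus\{0\}$ form an irreducible representation of $\GL(n,\Z)$ of dimension $2^n-2$. An elementary matrix acts on it with order $2$, so it is not rational.
\hfill\qed

\medskip
{\bf Open problem:} For even $n\geq4$, find the least dimension of an \emph{irreducible} representation of $\Out(F_n)$ that does not factor through $\GL(n,\Z)$. Theorem~\ref{t:exp} shows that it is at least $2^n-1$, but the representation of Proposition~\ref{p:affine} descends to $\Out(F_n)$ only for odd $n$.

\end{document}
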